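\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\medskip}

\title{\bf Lipschitz Embeddings of Compact Sub-Riemannian Manifolds into Euclidean Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sub-Riemannian structure of varying rank on a compact manifold is given by finitely many smooth, Lie bracket generating vector fields. We determine when its Carnot--Carath\'eodory distance admits a bi-Lipschitz embedding into a Euclidean space. No genericity or analyticity is assumed, and the singular locus is arbitrary. Such an embedding exists if and only if there is one into Hilbert space, and if and only if a function built from the Lie brackets decays at an explicit logarithmic rate. The same function decides embeddability into $L^p$ for $2<p<\infty$. Every compact sub-Riemannian surface embeds, whereas in dimension four the answer cannot be read from the blow-up limits.
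\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_m$ be smooth vector fields on a compact connected manifold $M$ of dimension $n$. Assume that their brackets of length at most $s$ span every tangent space, where $s\ge2$. The least time needed to join two points by a trajectory of
\[
\dot q=\sum_{i=1}^m u_iX_i(q),\qquad \sum_{i=1}^m u_i^2\le1,
\]
is the Carnot--Carath\'eodory distance $d$. The rank of the family may vary from point to point. Every rank-varying sub-Riemannian distance on $M$, in particular every almost-Riemannian one \cite{ABS,BCGS}, is of this form. We say that $(M,d)$ \emph{embeds} into a Banach space if it is bi-Lipschitz homeomorphic to a subset of it.

Deciding which metric spaces embed into some $\R^N$ is a basic problem of metric geometry (see \cite{Hei}). For sub-Riemannian manifolds it is understood where the structure is equiregular. As Semmes observed \cite{Sem}, Pansu's differentiation theorem \cite{Pan} excludes the Heisenberg group, and the same argument excludes any equiregular structure that is not Riemannian. It says nothing about structures that are Riemannian outside a singular locus. Seo \cite{Seo} showed that the Grushin plane does embed. Wu \cite{Wu1} and Romney and Vellis \cite{RV} found the optimal target dimension for the Grushin plane and its powers. Further Grushin-type spaces are treated in \cite{Wu2,Rom}, and submanifolds of the Heisenberg group in \cite{CLVZ}. These results concern particular classes of models. To our knowledge the literature contains no criterion for general smooth structures, even on surfaces.

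A related problem is the Lipschitz classification of Boscain, Charlot, Ghezzi and Sigalotti \cite{BCGS}. The Lipschitz class of $d$ depends only on the module $\Delta$ generated by the $X_i$. Hence one may change generators, bring them to a normal form along the singular locus, and use the Ball-Box Theorem to turn a metric question into a question about brackets. In \cite{BCGS} this is done with the three generic normal forms on a surface. We use the Ball-Box Theorem at every point and scale, with a compact family of normal forms that is stable under rescaling and under restriction to suitable hypersurfaces.

The invariant that results is a function $\kappa(\eta)$, the \emph{shear modulus} (Definition~\ref{kappa}). One looks at the points and scales where the structure is a cone up to an error $\eta$, and at the translations that preserve this cone up to the same error. Then $\kappa(\eta)$ measures how far a horizontal translation can be from commuting with the other ones. Our main result is the following.

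\begin{theorem}\label{main}
Let $(M,d)$ be as above and let $2\le p<\infty$. The following are equivalent.
\begin{itemize}
\item[(a)] $(M,d)$ embeds into $L^p$.
\item[(b)] $(M,d)$ embeds into $\ell^p$.
\item[(c)] $\kappa(\eta)=O(|\log\eta|^{-1/p})$ as $\eta\to0$.
\end{itemize}
For $p=2$ they hold if and only if $(M,d)$ embeds into $\R^N$ for some $N$.
\end{theorem}

Lang and Plaut \cite{LP} asked whether every doubling subset of Hilbert space embeds into some $\R^N$. A negative answer has recently been announced \cite{OAI}. Theorem~\ref{main} shows that the answer is positive for compact sub-Riemannian manifolds.

In low dimension the criterion simplifies. Limit kernels, which encode the blow-ups of $M$ with moving base point, are defined in Section~\ref{secshear}.

\begin{corollary}\label{low}
If $n\le2$, then $(M,d)$ embeds into a Euclidean space. If $n=3$, it does so if and only if no limit kernel is a graded ideal with Heisenberg quotient.
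\end{corollary}

In dimension four no criterion in terms of limit kernels is possible, and every rate in (c) is attained.

\begin{corollary}\label{four}
There are smooth structures $\mathcal S_\gamma$, $\gamma>0$, on the $4$-torus which all have the same limit kernels, and such that $\mathcal S_\gamma$ embeds into $L^p$, $2\le p<\infty$, if and only if $p\ge2\gamma$. In particular $\mathcal S_\gamma$ embeds into a Euclidean space if and only if $\gamma\le1$.
\end{corollary}

Doubling subsets of $L^p$, $p>2$, with no Euclidean embedding were constructed by Lafforgue and Naor \cite{LN2}. The examples above are smooth compact manifolds.

Several tools are adapted from earlier work. Lemma~\ref{glue} is a version of Seo's gluing argument \cite{Seo}. Lemma~\ref{LPlem} is a vertical versus horizontal inequality in the manner of \cite{ANT,LN1}. The stopping-time induction is modelled on that of Fefferman and Phong \cite{FP}. The sum over scales follows Assouad \cite{Ass}. Taking each increment orthogonal to the previous derivatives goes back to Nash \cite{Nash}, and was used for snowflaked Carnot groups by Tao \cite{Tao} and Ryoo \cite{Ryoo}.

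The paper is organized as follows. Section~\ref{secprel} collects the scaling theory that we use and a gluing lemma. Section~\ref{secshear} defines the shear modulus and computes it for $\mathcal S_\gamma$. Theorem~\ref{main} is proved in Section~\ref{secproof}: the necessity of (c) in Section~\ref{secnec} and its sufficiency in Section~\ref{secsuf}. Corollary~\ref{low} is deduced in Section~\ref{seclow}.

\section{Preliminaries}\label{secprel}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Constants may depend on the structure, on $p$ and on data that have been fixed, but never on points, scales or $\eta$. The Euclidean ball of radius $t$ about the origin is $\B_t$, and $\B=\B_1$.

Let $\g=\g_1\oplus\dots\oplus\g_s$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$, with dilations $D_\lambda$. Fix a basis $(e_I)$ made of iterated brackets of the generators, and declare it orthonormal. Let $|I|$ be the degree of $e_I$, and let $X_I$ be the corresponding bracket of the $X_i$. For $\zeta=\sum\zeta_Ie_I$ and $0<r\le1$ define the vector field
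\[
\zeta^r=\sum_I r^{|I|}\zeta_IX_I .
\]
A tuple $J=(I_1,\dots,I_n)$ is \emph{$A$-adapted at $(x,r)$} if every $e_I^r(x)$ is a linear combination of the $e_{I_j}^r(x)$ with coefficients of modulus at most $A$. A tuple of maximal determinant is $1$-adapted. We use the following uniform form of the Ball-Box Theorem.

\begin{theorem}[\cite{NSW,Str}]\label{nsw}
The space $(M,d)$ is doubling. For every $A$ there are $\eps,c>0$ such that, if $J$ is $A$-adapted at $(x,r)$, then $\psi(t)=\exp(\eps\sum_jt_je_{I_j}^r)(x)$ is a diffeomorphism of $\B\subset\R^n$ onto an open set, and:
\begin{itemize}
\item[(i)] the fields $\psi^*e_I^r$ are bounded in every $C^k$, uniformly in $(x,r)$, and $|\det(\psi^*e_{I_j}^r)_j|\ge c$;
\item[(ii)] $B(x,cr)\subset\psi(\B_{1/2})$, and $cr|t-t'|\le d(\psi(t),\psi(t'))\le c^{-1}r|t-t'|^{1/s}$.
\end{itemize}
\end{theorem}

We call $\psi$ a \emph{chart at $(x,r)$}. Brackets of length greater than $s$ are smooth combinations of the $X_I$. Hence, in such a chart and for bounded $\zeta,\xi\in\g$,
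\begin{equation}\label{hom}
[\zeta^r,\xi^r]=[\zeta,\xi]^r+O(r).
\end{equation}
The Campbell--Hausdorff formula holds with a remainder $O(r^{s+1})$ in fixed coordinates on $M$. Writing $*$ for the Campbell--Hausdorff product of $\g$, we get for bounded $\xi,\zeta$
\begin{equation}\label{bch}
d\big(\exp(\zeta^r)\exp(\xi^r)(x),\ \exp((\xi*\zeta)^r)(x)\big)\lesssim r^{1+1/s}.
\end{equation}
We also need the statement on canonical coordinates that underlies Theorem~\ref{nsw} (see \cite{NSW,Str}).

\medskip
\noindent{\bf (C)} \emph{Let $W_1,\dots,W_\ell$ be a frame on an $\ell$-manifold, and let $t\mapsto\exp(\sum t_iW_i)(x)$ be defined on $\B_c$. Suppose that on its image the structure functions of the frame and each of their iterated $W$-derivatives are bounded. Then, on a smaller ball, the pull-backs of the $W_i$ are bounded in every $C^k$ and their matrix is within $1/2$ of the identity. The radius and the bounds depend only on $\ell$, $c$ and the given bounds.}
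\medskip

Let $\mathcal E$ stand for a Euclidean space if $p=2$, and for $\ell^p$ if $p>2$. A set $P$ of pairs of points of a metric space is \emph{separated} if some Lipschitz map $F$ into $\mathcal E$ satisfies $|F(x)-F(y)|\ge d(x,y)$ for all $(x,y)\in P$. A family of such sets is \emph{uniformly separated} if the Lipschitz constants, and for $p=2$ the dimensions, are bounded. Finite unions of separated sets are separated.

A Lipschitz map from a subset of a doubling space into a Banach space extends to the whole space, with a loss in the Lipschitz constant that depends only on the doubling constant \cite{LeeN}. We use this freely. A function $\rho\ge0$ is called \emph{slow} if $\rho(y)\lesssim\rho(x)+d(x,y)$.

\begin{lemma}\label{glue}
Let $\rho$ be a slow function on a doubling space and let $0<a<A$.
\begin{itemize}
\item[(i)] The pairs with $a\rho(x)\le d(x,y)\le A\rho(x)$ are separated.
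\item[(ii)] Let $P$ be a set of pairs. If the pairs of $P$ contained in $B(z,a\rho(z))$ are separated uniformly in $z$, then the pairs of $P$ with $d(x,y)\le A\rho(x)$ are separated.
\end{itemize}
The bounds depend only on the constants in the hypotheses.
\end{lemma}

\begin{proof}
The function $\inf_x(\rho(x)+d(x,\cdot))$ is $1$-Lipschitz and comparable to $\rho$. So we may assume that $\rho$ is $1$-Lipschitz and that $a\le1$. Put $\eps=a/10$. Choose a maximal family of points $z_\alpha$ such that $\rho_\alpha:=\rho(z_\alpha)>0$ and $d(z_\alpha,z_\beta)\ge\eps\min(\rho_\alpha,\rho_\beta)$ for $\alpha\ne\beta$. The balls $B_\alpha=B(z_\alpha,\eps\rho_\alpha)$ cover $\{\rho>0\}$.

For a large constant $L$, call $\alpha$ and $\beta$ adjacent if $L^{-1}\le\rho_\alpha/\rho_\beta\le L$ and $d(z_\alpha,z_\beta)\le L\max(\rho_\alpha,\rho_\beta)$. By doubling this graph has bounded degree, so it can be coloured with boundedly many colours. Within one colour the balls $3B_\alpha$ are disjoint.

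Take cut-offs $\chi_\alpha,\chi'_\alpha$ with values in $[0,1]$ and Lipschitz constant $1/(\eps\rho_\alpha)$. Let them be equal to $1$ on $B_\alpha$ and $2B_\alpha$, and to $0$ outside $2B_\alpha$ and $3B_\alpha$, respectively. In case (ii) let $F_\alpha$ be the map given on $B(z_\alpha,a\rho_\alpha)$. For each colour the sums
\[
\Phi=\sum\rho_\alpha\chi_\alpha,\qquad \Psi=\sum\chi'_\alpha\,(F_\alpha-F_\alpha(z_\alpha))
\]
are Lipschitz.

Let $x\in B_\alpha$ and $d(x,y)\le A\rho(x)$, and use the colour of $\alpha$. If $y\in2B_\alpha$, then $d(x,y)<a\rho(x)$. This is excluded in (i), and in (ii) the pair is separated by $\Psi$. Suppose $y\notin2B_\alpha$. If $y\in2B_\beta$ with $\beta$ of the same colour, then $\rho_\beta$ and $d(z_\alpha,z_\beta)$ are $\lesssim\rho_\alpha$, so non-adjacency forces $\rho_\beta<\rho_\alpha/L$. Hence $\Phi(x)-\Phi(y)\ge\rho_\alpha/2\gtrsim d(x,y)$.
\end{proof}

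\begin{remark}\label{deep}\rm
Let $\rho$ be slow on a bounded doubling space. To separate the pairs with $d(x,y)\ge a\rho(x)$, it is enough to separate those with
\[
A(\rho(x)+\rho(y))\le d(x,y)\le1/A
\]
for one constant $A$. Indeed, for the other pairs $d(x,y)$ is comparable to $\rho(x)$, to $\rho(y)$ or to $1$, and Lemma~\ref{glue}(i) applies.
\end{remark}

\section{Kernels and shear modulus of a sub-Riemannian structure}\label{secshear}

The linear relations among the brackets at the point $x$ and the scale $r$ form the subspace
\[
K(x,r)=\{\zeta\in\g\mid\zeta^r(x)=0\},
\]
which has codimension $n$. Notice that $K(x,\lambda r)=D_{1/\lambda}K(x,r)$. The \emph{gap} between two subspaces is the norm of the difference of their orthogonal projections. A \emph{limit kernel} is a limit of subspaces $K(x_j,r_j)$ with $r_j\to0$. Such limits were used by Mohsen \cite{Moh} to describe the Gromov--Hausdorff limits of $(M,d/r_j,x_j)$. We shall not need that description.

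\begin{definition}\label{kappa}
Let $0<\eta\le1/2$. An \emph{$\eta$-triple} $(\h,v,b)$ consists of a graded subspace $\h\subset\g$ and of vectors $v\in\g_1$ and $b\in\g_w$, for some $w\ge1$, both of norm at most one, such that:
\begin{itemize}
\item[(i)] the gap between $\h$ and $K(x,r)$ is at most $\eta$ for some $x\in M$ and $0<r\le\eta$;
\item[(ii)] $\dist([v,\zeta],\h)\le\eta|\zeta|$ and $\dist([b,\zeta],\h)\le\eta|\zeta|$ for all $\zeta\in\h$.
\end{itemize}
Its \emph{shear} is $\dist([v,b],\h)^{1/2}$ if $w=1$, and $\dist([v,b],\h)$ if $w\ge2$. The \emph{shear modulus} $\kappa(\eta)$ is the supremum of the shears of all $\eta$-triples, or $0$ if there is none.
\end{definition}

The function $\kappa$ depends on the generators and on $s$. By Theorem~\ref{main}, condition (c) depends only on $\Delta$.

Let us compute an example. On the torus with coordinates $(x,y,z,u)$ modulo $2\pi$, let $\mathcal S_\gamma$ be generated by
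\[
X_1=\partial_x,\quad X_2=\partial_y-\cos x\,\partial_z,\quad X_3=\partial_u,\quad X_4=\sin u\,\partial_z,\quad X_5=h(x)\partial_z,
\]
where $h(x)=\exp(-|\sin x|^{-\gamma})$. We take $s=2$. The next proposition and Theorem~\ref{main} give Corollary~\ref{four}.

\begin{proposition}
For $\mathcal S_\gamma$ one has $\kappa(\eta)\approx|\log\eta|^{-1/(2\gamma)}$ as $\eta\to0$. The set of limit kernels does not depend on $\gamma$.
\end{proposition}

\begin{proof}
Write $e_{ij}=[e_i,e_j]$. The orthogonal complement of the kernel is spanned by $e_1,e_2,e_3$ and $n_1+n_2$, where
\[
n_1=\sin u\,e_4+h\,e_5,\qquad n_2=r(\cos u\,e_{34}+\sin x\,e_{12}+h'e_{15}).
\]
Notice that $|h'|\lesssim h^{1/2}$. As $r\to0$, the limits of the line through $n_1+n_2$ are the lines in $\operatorname{span}(e_4,e_5)$ and the lines through the points of $e_{34}+\operatorname{span}(e_4,e_5)$. This proves the second claim.

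Consider an $\eta$-triple with nonzero shear and $\eta$ small. Then $w=1$ and $\h^\perp\cap\g_2$ is a line, so $|n_1|\lesssim\eta|n_2|\lesssim\eta^2$. It follows that
\[
|\cos u|\approx1,\qquad h'=O(\eta),\qquad|\sin x|\lesssim|\log\eta|^{-1/\gamma}.
\]
Since $e_4$ is within $O(\eta)$ of $\h$, condition (ii) shows that the $e_3$-components of $v$ and $b$ are $O(\eta)$. Therefore $\dist([v,b],\h)\lesssim|\sin x|+\eta$, which is the upper bound.

For the lower bound take $u=0$, $r=\eta$ and $x$ with $h(x)=\eta^3$. Let $\h=\{e_1,e_2,e_3,n_2\}^\perp$. For small $\eta$, $(\h,e_1,e_2)$ is an $\eta$-triple, and $\dist(e_{12},\h)\approx|\sin x|\approx|\log\eta|^{-1/\gamma}$.
\end{proof}

\section{Lipschitz embeddings}\label{secproof}

We show that (a) implies (c), and that (c) yields an embedding into $\mathcal E$. The other implications in Theorem~\ref{main} are obvious.

\subsection{Necessity}\label{secnec}

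Let $f:M\to L^p$ be an embedding. Let $(\h,v,b)$ be an $\eta$-triple at $(x,r)$, with shear $k$ and $\eta$ small. Put $\Lambda=\eta^{-c_0}$, where $c_0>0$ is small and depends only on $s$. We must show that $k^p\log\Lambda\lesssim1$, so we may assume $k\ge\Lambda^{-1/2}$.

Let $\Gamma$ be the free nilpotent Lie group of step $s$ on two generators $V,Y$, graded so that they have degrees $1$ and $w$. Let $\|\cdot\|$ be a homogeneous norm on $\Gamma$ and let $Q$ be its homogeneous dimension. Let $\iota$ be the homomorphism from its Lie algebra to $\g$ with $\iota V=v$ and $\iota Y=b$. Set
\[
\Omega(g)=\exp((\iota\log g)^r)(x),\qquad\|\zeta\|_\h=\max_j\dist(\zeta_j,\h)^{1/j},
\]
where $\zeta_j$ is the component of $\zeta\in\g$ in $\g_j$.

\begin{lemma}\label{orbit}
If $\|g\|,\|g'\|\le\Lambda$, then $1+r^{-1}d(\Omega(g),\Omega(g'))\approx1+\|\iota\log(g^{-1}g')\|_\h$.
\end{lemma}

\begin{proof}
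Call a quantity \emph{negligible} if it is $O(\eta^c\Lambda^C)$ with $c,C>0$ depending only on $s$. By the choice of $c_0$, each negligible quantity below is small. Put $\rho=C_0\Lambda r$ with $C_0$ large, and
\[
\xi=D_{r/\rho}\,\iota\log g,\qquad\xi'=D_{r/\rho}\,\iota\log(g^{-1}g'),\qquad y=\Omega(g)=\exp(\xi^\rho)(x).
\]
Then $|\xi|,|\xi'|\lesssim1/C_0$. By \eqref{bch}, $r^{-1}d(\Omega(g'),\exp(\xi'^\rho)(y))$ is negligible.

Work in a chart at $(x,\rho)$. It contains the trajectories below if $C_0$ is large. Let
\[
\omega(z)=\sup\{|\zeta^\rho(z)|:\zeta\in\h,\ |\zeta|\le1\}.
\]
Since $\h$ is graded, $\omega(x)\lesssim\eta\Lambda^s$. The maps $\ad v$ and $\ad b$ preserve $\h$ up to $O(\eta)$, hence so do $\ad\xi$ and $\ad\xi'$. Along a trajectory of $\xi^\rho$, the derivative of $\zeta^\rho$ is $[\xi^\rho,\zeta^\rho]+O(|\zeta^\rho|)$. For unit $\zeta\in\h$ this is $O(\omega+\eta+\rho)$ by \eqref{hom}. The same holds for $\xi'$. By Gronwall's lemma, $\omega$ is negligible at $y$ and along the arc $\exp(t\xi'^\rho)(y)$, $0\le t\le1$.

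Let $\xi''$ be the component of $\xi'$ orthogonal to $\h$. Gronwall's lemma and Theorem~\ref{nsw}(ii) now show that $r^{-1}d(\exp(\xi'^\rho)(y),\exp(\xi''^\rho)(y))$ is negligible.

Put $H=\|\iota\log(g^{-1}g')\|_\h$ and $\lambda=C_1(1+H)\lesssim\Lambda$, with $C_1$ large. Since $\omega(y)$ is negligible, so is the gap between $\h$ and $K(y,\rho)$, and hence the gap between $\h$ and $K(y,\lambda r)$. In a chart at $(y,\lambda r)$ we therefore have $|\zeta^{\lambda r}(y)|\approx|\zeta|$ for $\zeta\perp\h$.

Now $\xi''^\rho=\zeta^{\lambda r}$ for some $\zeta\perp\h$ with $|\zeta|\lesssim1/C_1$. Moreover $|\zeta|\gtrsim C_1^{-s}$ if $H\ge1$. For $C_1$ large this field has small $C^1$ norm, so its flow moves $y$ by an amount comparable to $|\zeta|$ in the chart. Theorem~\ref{nsw}(ii) concludes the proof.
\end{proof}

We view $V$, $Y$ and $T=[V,Y]$ as left-invariant fields, and we put
\[
S_tu(g)=u(ge^{2tV})-2u(ge^{tV})+u(g).
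\]

\begin{lemma}\label{LPlem}
Let $u:\Gamma\to L^p$ be smooth with compact support, and let $t_0>0$. Then
\begin{align}
\sum_{j\in\mathbb Z}(2^jt_0)^{-p}\|S_{2^jt_0}u\|_p^p&\lesssim\|Vu\|_p^p,\label{lp1}\\
\sum_{j\in\mathbb Z}2^{-jp}\|u(\cdot\,e^{4^jT})-u\|_p^p&\lesssim\|Vu\|_p^p+\|Yu\|_p^p\qquad\text{if }w=1.\label{lp2}
\end{align}
\end{lemma}

\begin{proof}
By Fubini's theorem we may assume that $u$ is scalar. We have
\[
t^{-1}S_tu(g)=\int\chi(\tau)\,Vu(ge^{t\tau V})\,d\tau,\qquad\chi=1_{[1,2]}-1_{[0,1]}.
\]
As an operator acting on $Vu$, this family is bounded from $L^\infty$ to $\ell^\infty(L^\infty)$. It is bounded from $L^2$ to $\ell^2(L^2)$ by the spectral theorem, because $\sum_j|\hat\chi(2^j\lambda)|^2$ is bounded. Interpolation gives \eqref{lp1}.

Let $w=1$, $L=-V^2-Y^2$ and $P_t=e^{-tL}$. The heat kernel is a Schwartz function \cite{FS}. By homogeneity, the operators $t^{1/2}P_tV$, $t^{1/2}P_tY$ and $tTP_t$ are uniformly bounded on every $L^q$. So the map
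\[
(f_1,f_2)\mapsto t^{1/2}P_t(Vf_1+Yf_2)
\]
is bounded from $L^\infty$ to $L^\infty(dt/t;L^\infty)$. It is also bounded from $L^2$ to $L^2(dt/t;L^2)$, because $\int_0^\infty\|P_tf\|_2^2\,dt=\frac12\|L^{-1/2}f\|_2^2$ and $L^{-1/2}V$, $L^{-1/2}Y$ are contractions. By interpolation, the function $E(t)=t^{1/2}\|P_tLu\|_p$ satisfies
\[
\int_0^\infty E(t)^p\,\frac{dt}t\lesssim\|Vu\|_p^p+\|Yu\|_p^p.
\]
From $u=2\int_0^\infty P_tP_tLu\,dt$ we get
\[
\tau^{-1/2}\|u(\cdot\,e^{\tau T})-u\|_p\lesssim\int_0^\infty\min(t/\tau,\tau/t)^{1/2}E(t)\,\frac{dt}t,
\]
and \eqref{lp2} follows from Schur's test.
\end{proof}

Consider the map $r^{-1}(f\circ\Omega-f(x))$ on $\{\|g\|\le\Lambda\}$. Mollify it at unit scale and multiply it by a cut-off at scale $\Lambda$. By Lemma~\ref{orbit} we obtain a smooth compactly supported map $u$ with $\|Vu\|_p^p+\|Yu\|_p^p\lesssim\Lambda^Q$ and
\begin{equation}\label{u}
1+|u(g)-u(g')|\approx1+\|\iota\log(g^{-1}g')\|_\h\qquad\text{for }\|g\|,\|g'\|\le c\Lambda.
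\end{equation}
Below, $g$ ranges over a smaller ball, whose measure is $\approx\Lambda^Q$.

Suppose that $w=1$. If $C/k\le2^j\le c'\Lambda$, then \eqref{u} gives $|u(ge^{4^jT})-u(g)|\gtrsim2^jk$. There are $\gtrsim\log\Lambda$ such $j$, so \eqref{lp2} yields $k^p\log\Lambda\lesssim1$.

Suppose that $w\ge2$. Let $\lambda=2^j\ge1$ and $g'=ge^{\lambda^wY}$, and put
\[
U(t)=u(g'e^{\lambda tV})-u(ge^{\lambda tV}).
\]
As long as the points stay in the range of \eqref{u}, we have $1+|U(t)|\approx1+\lambda H(t)$, where
\[
H(t)=\max_{0\le i\le s-w}\Big(\frac{t^i}{i!}\dist((\ad v)^ib,\h)\Big)^{1/(w+i)}.
\]
This function is continuous and nondecreasing. It satisfies
\[
H(0)\le1,\qquad H(t)\ge(kt)^{1/(w+1)},\qquad H(Lt)\le L^{1-1/s}H(t)\quad(L\ge1).
\]
Fix a large constant $H_0$ and choose $t_0$ with $H(t_0)=H_0$. Then $1\lesssim t_0\lesssim1/k$. The quotients $U_i=2^{-i}(U(2^it_0)-U(0))$ satisfy $|U_0|\ge cH_0\lambda$ and $|U_i|\le C2^{-i/s}H_0\lambda$. Hence there is a constant $i_0$ such that $|U_{i+1}-U_i|\gtrsim\lambda$ for some $i<i_0$. With $t=2^{i+j}t_0$, this says that
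\[
|S_tu(g')-S_tu(g)|\gtrsim\lambda\gtrsim kt.
\]
All this is valid when $1\le2^j\le c'k\Lambda$. Integrating in $g$ and using the right invariance of Haar measure, we get for each such $j$
\[
\sum_{i<i_0}(2^{i+j}t_0)^{-p}\|S_{2^{i+j}t_0}u\|_p^p\gtrsim k^p\Lambda^Q.
\]
Again there are $\gtrsim\log\Lambda$ such $j$, and \eqref{lp1} yields $k^p\log\Lambda\lesssim1$. This proves that (a) implies (c).

\subsection{Sufficiency}\label{secsuf}

In this section we assume (c). We first introduce the normal forms on which the proof is based.

\begin{definition}
A \emph{patch} of dimension $\ell$ consists of the following data:
\begin{itemize}
\item a scale $R\in(0,1]$ and a smooth map $\varphi:\B\to M$, where $\B\subset\R^\ell$;
\item a frame $Z_1,\dots,Z_\ell$ on $\B$, with weights $w_i\in\{1,\dots,s\}$;
\item a tuple $J$ such that the $X_{I_j}$ are independent along $\varphi$, and the space $\mathfrak v=\operatorname{span}(e_{I_j})$;
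\item a finite list of smooth functions $f$ on $\B$, each with an order $o(f)\in\mathbb Z$.
\end{itemize}
The list must contain:
\begin{itemize}
\item the entries $\pi_I^j$, of order $|I_j|-|I|$, of the projection $\pi(y):\g\to\mathfrak v$ with kernel $K(\varphi(y),R)$;
\item the components $\xi_i^j$, of order $|I_j|-w_i$, of the vectors $\xi_i(y)\in\mathfrak v$ with $d\varphi(Z_i)=\xi_i^R$;
\item the components $\bar\xi^k_j$, of order $w_k-|I_j|$, of linear forms $\bar\xi^k(y)$ on $\mathfrak v$ with $\bar\xi^k(\xi_i)=\delta_i^k$;
\item the functions $c_{ij}^k$, of order $w_k-w_i-w_j$, defined by $[Z_i,Z_j]=\sum_kc_{ij}^kZ_k$.
\end{itemize}
Put $\varrho(x,y)=R^{-1}d(\varphi(x),\varphi(y))$. A family of patches is \emph{bounded} if the lengths of the lists and the orders are bounded, the $Z_i$ and the listed functions are bounded in every $C^k$, and, uniformly,
\[
|\det(Z_i)|\gtrsim1,\qquad|x-y|\lesssim\varrho(x,y)\lesssim|x-y|^{1/s}.
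\]
\end{definition}

Splitting a bounded family into finitely many, we may always assume that its discrete data are fixed. The spaces $(\B,\varrho)$ are uniformly doubling.

For a word $\alpha=(i_1,\dots,i_k)$, possibly empty, let $Z^\alpha=Z_{i_1}\cdots Z_{i_k}$ and $w(\alpha)=w_{i_1}+\dots+w_{i_k}$. We give $Z^\alpha f$ the order $o(f)-w(\alpha)$. The \emph{stopping scale} of the patch is
\[
\theta(x)=\min\Big\{1,\ \max_{f,\ w(\alpha)<o(f)}|Z^\alpha f(x)|^{1/(o(f)-w(\alpha))}\Big\},
\]
an empty maximum being $0$. Thus a derivative of order $k\ge0$ is $O(\theta^k)$. The next lemma says that the normal form persists at all scales above $\theta$.

\begin{lemma}\label{resc}
Fix a bounded family and $C_0\ge1$, and let $\eps>0$ be small enough. For $x\in\B_{3/4}$ and $0<r\le1$ with $\theta(x)\le C_0r$, put
\[
\Phi_{x,r}(t)=\exp\Big(\eps\sum_it_ir^{w_i}Z_i\Big)(x),\qquad t\in\B.
\]
The scale $Rr$, the map $\varphi\circ\Phi_{x,r}$, the frame $\Phi_{x,r}^*(r^{w_i}Z_i)$ and the functions $r^{-o(f)}f\circ\Phi_{x,r}$ form a patch, called the \emph{rescaling at $(x,r)$}. These rescalings form a bounded family. Moreover:
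\begin{itemize}
\item[(i)] $\Phi_{x,r}(\B_{1/2})$ contains every $y$ with $\varrho(x,y)\le cr$;
\item[(ii)] $\theta\lesssim r$ on $\Phi_{x,r}(\B)$, and $\theta$ is slow on $(\B_{3/4},\varrho)$.
\end{itemize}
\end{lemma}

\begin{proof}
The orders are chosen so that the rescaled data satisfy the defining relations of a patch. For small $\eps$ the map $\Phi_{x,1}$ is an embedding. So is $\Phi_{x,r}$, which is $\Phi_{x,1}$ composed with a linear contraction.

The functions $f_\alpha=r^{w(\alpha)-o(f)}Z^\alpha f$ satisfy $r^{w_i}Z_if_\alpha=f_{i\alpha}$. Those with $w(\alpha)\ge o(f)$ are bounded everywhere. The finitely many others are bounded at $x$. Along each ray of $\Phi_{x,r}$ they solve a linear system of differential equations with bounded coefficients and bounded source. Hence every $f_\alpha$ is bounded on $\Phi_{x,r}(\B)$, and $\theta\lesssim r$ there. This applies to the structure functions, so (C) gives the $C^k$ bounds and the bound on the determinant.

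Since the rescaled $\pi$ is bounded, $J$ is adapted at $(\varphi(x),Rr)$. Let $\psi$ be the corresponding chart. The differential of $\psi^{-1}\circ\varphi\circ\Phi_{x,r}$ is given, in bounded frames, by the rescaled matrix $(\xi_i^j)$. This matrix is bounded in every $C^k$ and has a bounded left inverse. For small $\eps$ the map is therefore defined on $\B$, bounded in every $C^k$ and uniformly bi-Lipschitz. Theorem~\ref{nsw}(ii) gives the inequalities for the rescaled distance.

Suppose $y\notin\Phi_{x,r}(\B_{1/2})$. Then either $y\in\Phi_{x,r'}(\partial\B_{1/2})$ for some $r'\in[r,1]$, or $y\notin\Phi_{x,1}(\B_{1/2})$. In both cases $\varrho(x,y)\gtrsim r$, which proves (i). Slowness follows by taking $r=\theta(x)+\varrho(x,y)/c$ when this is at most $1$, and is trivial otherwise.
\end{proof}

In particular, let $x\in\B_{1/2}$ and let $\varrho(x,y)+\theta(x)$ be small. Then $y=\exp(\sum\tau_iZ_i)(x)$, and $\|\tau\|:=\max_i|\tau_i|^{1/w_i}$ satisfies
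\begin{equation}\label{bb}
\|\tau\|+\theta(x)\approx\varrho(x,y)+\theta(x).
\end{equation}
Moreover $\theta\lesssim\varrho(x,y)+\theta(x)$ along the arc $\exp(t\sum\tau_iZ_i)(x)$, $0\le t\le1$.

\begin{proposition}\label{key}
For every bounded family of patches and every $a>0$, the pairs $x,y\in\B_{1/2}$ with $\varrho(x,y)\ge a\theta(x)$ are uniformly separated.
\end{proposition}

The rest of the argument has five steps. The first deduces the embedding from Proposition~\ref{key}. The second normalizes the listed functions. The third lowers the dimension of the patch whenever this is possible. When it is not, the fourth step bounds the brackets by means of $\kappa$, and the fifth constructs the map.

\medskip
{\bf Step 1.} Assume Proposition~\ref{key}. We prove the following by induction on $q$. For every $A$ there is $c>0$ such that the pairs in $B(x,cR)$ are uniformly separated whenever some tuple $J$ with $\sum|I_j|\le q$ is $A$-adapted at $(x,R)$. For $q<n$ there is nothing to prove.

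Let $\varphi$ be the chart of $J$ at $(x,R)$, and put $Z_j=\varphi^*e_{I_j}^R$ and $w_j=|I_j|$. By Theorem~\ref{nsw} this defines a bounded family of patches, in which $\xi$ and $\bar\xi$ are identity matrices. Let
\[
\theta_0(y)=\min\Big\{1,\ \max_{|I|<|I_j|}|\pi_I^j(y)|^{1/(|I_j|-|I|)}\Big\}\le\theta(y).
\]
If $\theta_0(y)\le r\le1$ and $r>0$, then $J$ is adapted at $(\varphi(y),Rr)$ with a uniform constant. Theorem~\ref{nsw}(i) at that point and scale gives $|Z^\alpha f(y)|\lesssim r^{o(f)-w(\alpha)}$. Hence $\theta\approx\theta_0$.

Take $r=\theta_0(y)>0$. Some entry with $|I|<|I_j|$ satisfies $r^{|I|-|I_j|}|\pi_I^j(y)|\ge1$. Replacing $I_j$ by $I$ gives a tuple of smaller total degree which is still adapted at $(\varphi(y),Rr)$ with a uniform constant. By induction the pairs in the $\varrho$-ball of radius $c\theta(y)$ about $y$ are uniformly separated. Lemma~\ref{glue}(ii) then separates the pairs $(y,y')$ in $\B_{1/2}$ with $\varrho(y,y')\le\theta(y)$, and Proposition~\ref{key} separates the others. This completes the induction.

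Take $R=1$, $A=1$ and $q=ns$, and apply Lemma~\ref{glue}(ii) with $\rho$ constant. All pairs of $M$ are separated, that is, $M$ embeds into $\mathcal E$.

\medskip
{\bf Step 2.} We prove Proposition~\ref{key} by induction on $\ell$, the case $\ell=0$ being trivial. For fixed $\ell$ we use a second induction.

Let $f$ range over the listed functions of positive order. Say that a bounded family has \emph{type} $(\nu_f)$, with $0\le\nu_f\le o(f)+1$, if in each patch there are numbers $\lambda_f>0$ such that the functions $g_f=f/\lambda_f$ are uniformly bounded in every $C^k$, and each $f$ satisfies one of the following:
\begin{itemize}
\item $\nu_f=o(f)+1$ and $\lambda_f=1$;
\item $\nu_f\le o(f)$, and $|Z^\alpha g_f|\gtrsim1$ on $\B$ for some word $\alpha$ of weight $\nu_f$.
\end{itemize}
Every bounded family has the type $\nu_f=o(f)+1$. The second induction is on $\sum\nu_f$.

Add each $g_f$ to the list, with order $\nu_f$. The enlarged patches form a bounded family, with stopping scale $\theta^*\ge\theta$. Let $P$ be the set of pairs in Proposition~\ref{key}. We claim that, for a small constant $c$, the pairs of $P$ in the ball of radius $c\theta^*(z)$ about any $z\in\B_{1/2}$ are uniformly separated.

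Put $r=\theta^*(z)>0$. If $\theta(z)=r$, then $\theta\gtrsim r$ on that ball by slowness, and the ball contains no pair of $P$. Otherwise
\[
|Z^\alpha g_f(z)|\ge r^{\nu_f-w(\alpha)}
\]
for some $f$ and some $\alpha$ with $w(\alpha)<\nu_f$. Rescale the enlarged patch at $(z,r)$, with $\eps$ so small that the rescaled $Z^\alpha g_f$ has modulus at least $1/2$ on $\B$. Then forget the added functions.

The patches obtained in this way form finitely many bounded families. In each of them one index $\nu_f$ has dropped to $w(\alpha)$. The other indices are unchanged, since functions of order zero are unaffected by rescaling. The new distance is $\varrho/r$, and the new stopping scale is at most $\theta/r$. The second induction and Lemma~\ref{resc}(i) prove the claim.

By Lemma~\ref{glue}(ii), the pairs of $P$ with $\varrho(x,y)\le\theta^*(x)$ are separated. By Remark~\ref{deep}, it remains to separate the pairs in $\B_{1/2}$ with
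\begin{equation}\label{star}
A(\theta^*(x)+\theta^*(y))\le\varrho(x,y)\le1/A,
\end{equation}
for a constant $A$ that we may choose as large as we like. From now on Lemma~\ref{resc} and \eqref{bb} are applied to the enlarged patches.

\medskip
{\bf Step 3.} Suppose that $1\le\nu_f\le o(f)$ for some $f$. Write the corresponding derivative as $Z^\alpha g_f=Z_ju$. Then $u$ is a derivative of $g_f$ of order $w_j$, and $|Z_ju|\gtrsim1$. Let $\Sigma=\{u=0\}$.

Let $(x,y)$ satisfy \eqref{star}. Since $|u(x)|\le\theta^*(x)^{w_j}$, the flow of $\pm Z_j$ takes $x$ to a point $x'\in\Sigma$ in time $\lesssim\theta^*(x)^{w_j}$. By \eqref{bb},
\[
\varrho(x,x')+\theta^*(x')\lesssim\theta^*(x).
\]
Define $y'$ in the same way. By the implicit function theorem, we can choose boundedly many uniformly smooth and uniformly bi-Lipschitz parametrizations of pieces of $\Sigma$ by the unit ball of $\R^{\ell-1}$, so that for $A$ large one of them maps $\B_{1/2}$ onto a set containing $x'$ and $y'$.

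Each parametrization carries a patch of dimension $\ell-1$. We keep $R$, $J$ and the restrictions of $\varphi$, of $\pi$ and of the $\bar\xi^k$ with $k\ne j$. For $i\ne j$ we keep the weight $w_i$ and set
\[
Z_i'=Z_i-\frac{Z_iu}{Z_ju}Z_j,\qquad\xi'_i=\xi_i-\frac{Z_iu}{Z_ju}\xi_j.
\]
Since $Z_i'u=0$, the new structure functions are the coefficients of the $Z_k$, $k\ne j$, in the brackets of the $Z'_i$. We list only the required functions. These patches form a bounded family.

The quotient $Z_iu/Z_ju$ has order $w_j-w_i$. Consequently each $Z'$-derivative of order $k$ of a new listed function is a polynomial in $1/Z_ju$ and in derivatives of functions of the enlarged list, all of whose monomials have total order $k$. For $k>0$ it is therefore $O((\theta^*)^k)$. So the new stopping scale $\theta'$ satisfies $\theta'\lesssim\theta^*$ on $\Sigma$.

For $A$ large, $\varrho(x',y')\ge\theta'(x')$. By induction on $\ell$, the pairs $(x',y')$ are separated by a map $F$ whose Lipschitz constant does not depend on $A$. Extend $F$ to $\B$. Then
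\[
|F(x)-F(y)|\ge\varrho(x,y)-C(\theta^*(x)+\theta^*(y))\ge\tfrac12\varrho(x,y)
\]
for $A$ large. This settles the present case.

\medskip
{\bf Step 4.} We are left with the case where each $\nu_f$ is $0$ or $o(f)+1$. If $\nu_f=0$, then $|f|\approx\lambda_f$ on all of $\B$. Let $\sigma$ be the largest of the numbers $\lambda_f^{1/o(f)}$ with $\nu_f=0$, or $0$ if there is none. Then $\sigma\lesssim\theta^*$ everywhere. Put
\[
\omega(r)=r+\sigma/r.
\]
If $\theta^*(x)\lesssim r\le1$, the rescaling at $(x,r)$ has the following property.

\medskip
\noindent{\bf (F)} \emph{In every $C^k$, the functions of the original list with nonzero order are $O(\omega(r))$, and those of order zero differ from their value at the origin by $O(\omega(r))$.}
\medskip

For orders $\le0$ this is clear. If $\nu_f=o(f)+1$, the rescaled $f$ is $r$ times the rescaled $g_f$, which is bounded. If $\nu_f=0$, it is $O((\sigma/r)^{o(f)})$.

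Let $\delta(x)$ be the largest of the following numbers, or $0$ if there is none:
\[
|c_{ij}^k(x)|^{1/2}\quad(w_i=w_j=1,\ w_k=2),\qquad|c_{ij}^k(x)|\quad(w_i=1,\ w_j\ge2,\ w_k=w_j+1).
\]
Notice that $|\delta(x)-\delta(y)|\lesssim\varrho(x,y)^{1/2}$. The next lemma is the only place where (c) is used.

\begin{lemma}\label{small}
On $\B_{3/4}$ one has $\delta^p\lesssim(1+|\log\theta^*|)^{-1}$, where the right-hand side is $0$ if $\theta^*=0$.
\end{lemma}

\begin{proof}
We may assume that $\theta^*(x)$ is small. Let $r>0$ be small with $\theta^*(x)\le r^2$, so that $\omega(r)\lesssim r$. Rescale at $(x,r)$ and keep the same letters for the rescaled data. Put $\rho=Rr$, where $R$ is the original scale, and read $\varphi$ in the chart of $J$ at $(\varphi(0),\rho)$.

Let $\pi^0$ and $b_i$ consist of the entries of order zero of $\pi(0)$ and $\xi_i(0)$. Then $\pi^0$ is a graded projection onto $\mathfrak v$, and $b_i\in\g_{w_i}$. By (F),
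\[
\pi=\pi^0+O(r),\qquad\xi_i=b_i+O(r)\qquad\text{in }C^1.
\]
So the graded subspace $\h=\ker\pi^0$ has gap $O(r)$ from $K(\varphi(0),\rho)$. For unit $\zeta\in\h$ we also get
\[
\zeta^\rho\circ\varphi=O(r),\qquad b_i^\rho\circ\varphi=Z_i\varphi+O(r)\qquad\text{in }C^1.
\]
Therefore, at the point $\varphi(0)$,
\begin{align*}
[b_i^\rho,\zeta^\rho]&=Z_i(\zeta^\rho\circ\varphi)+O(r)=O(r),\\
[b_i^\rho,b_j^\rho]&=Z_iZ_j\varphi-Z_jZ_i\varphi+O(r)=\textstyle\sum_kc_{ij}^kZ_k\varphi+O(r).
\end{align*}
By \eqref{hom} this means that
\[
\pi^0[b_i,\zeta]=O(r),\qquad\pi^0[b_i,b_j]=\textstyle\sum_kc_{ij}^k(0)\,\xi_k(0)+O(r).
\]
By the first relation, if $w_i=1$ then $(\h,b_i/C,b_j/C)$ is a $Cr$-triple. Applying $\bar\xi^k(0)$ to the second gives $|c_{ij}^k(0)|\lesssim\dist([b_i,b_j],\h)+r$. The functions that define $\delta$ have order zero, so
\[
\delta(x)\lesssim\kappa(Cr)+r^{1/2}.
\]
Take $r=\theta^*(x)^{1/2}$, or let $r\to0$ if $\theta^*(x)=0$, and use (c).
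\end{proof}

{\bf Step 5.} We now separate the pairs \eqref{star}. Put
\[
\beta=\frac1{s+1}\le\frac13,\qquad\mu(y,r)=\delta(y)+\omega(r)^\beta,\qquad E_r=\{x\in\B_{1/2}\mid\theta^*(x)\le r\}.
\]
Let $|\cdot|_r$ be the continuous Riemannian norm on $\B$ with orthonormal frame
\[
\frac r{\mu(\cdot,r)}Z_i\quad(w_i=1),\qquad r^{w_i}Z_i\quad(w_i\ge2),
\]
and let $d_r$ be its distance. The unit balls of $d_r$ are elongated in the directions of weight one. We first check that they are not distorted by this.

Fix $x\in E_r$ with $r\le1$, and put $\mu=\mu(x,r)\lesssim1$. Let $W_i$ be the frame above with $\mu(\cdot,r)$ frozen at the value $\mu$. Rescale at $(x,r')$, where $r'=r/\mu$ and thus $r\lesssim r'\le r^{1-\beta}$. Then
\[
W_i=m_i\,r'^{w_i}Z_i,\qquad m_i=1\ \ (w_i=1),\qquad m_i=\mu^{w_i}\ \ (w_i\ge2).
\]
The structure functions of $W$ are the rescaled $c_{ij}^k$ multiplied by $m_im_j/m_k\lesssim\mu^{-s}$. Since
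\[
\mu^{-s}\omega(r')\lesssim\mu^{-s-1}\omega(r)\le1,
\]
the error terms in (F) contribute bounded amounts, with all their $W$-derivatives. It remains to consider the values $c_{ij}^k(x)$ with $w_k=w_i+w_j$. Their factor is $1$, $\mu^{-1}$ or $\mu^{-2}$ according as none, one or both of $w_i,w_j$ equal one. The products are bounded because $\delta(x)\le\mu$.

By (C), for a small constant $\eps'$, the frame $W$ is uniformly smooth and uniformly nondegenerate in the coordinates
\[
\Psi_{x,r}(t)=\exp\Big(\eps'\sum t_iW_i\Big)(x),\qquad t\in\B.
\]
This map is injective, being $\Phi_{x,r'}$ composed with a linear contraction. On its image $\delta$ varies by $O(r^{(1-\beta)/2})=O(r^\beta)$, so $\mu(\cdot,r)\approx\mu$ there. Hence there is a constant $c_1$ such that the $d_r$-ball of radius $c_1$ about $x$ lies in $\Psi_{x,r}(\B_{1/2})$, and on this ball $d_r$ is comparable to the Euclidean distance in $t$.

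\smallskip
\emph{One scale.} Let $(x,y)$ satisfy \eqref{star}, and write $y=\exp(\sum\tau_iZ_i)(x)$. By \eqref{bb}, $\|\tau\|\approx\varrho(x,y)$ for $A$ large. Let $\eta_0<1$ be a small constant, to be fixed later. If $|\tau_i|\ge\eta_0\|\tau\|$ for some $i$ of weight one, then $|x-y|\gtrsim\varrho(x,y)$. These pairs are separated by a multiple of the identity of $\B$, which is Lipschitz for $\varrho$. So we assume
\begin{equation}\label{vert}
|\tau_i|<\eta_0\|\tau\|\qquad\text{whenever }w_i=1.
\end{equation}
Choose $r=2^{-j}$ with $L\|\tau\|\le r<2L\|\tau\|$, where $L$ is a large constant. For $A$ large we have $r\le1$ and $x\in E_r$. The maximum defining $\|\tau\|$ is attained at a weight $\ge2$. Reading $y$ in the coordinates $\Psi_{x,r}$, we find
\[
L^{-s}\lesssim d_r(x,y)\lesssim L^{-1}.
\]
Fix $L$ so that $d_r(x,y)\le c_1/4$.

Let $\lambda>0$ be a small constant. For each dyadic $r\le1$ choose a maximal set $\{x_\alpha\}\subset E_r$ whose points have mutual $d_r$-distance at least $\lambda$. Using $\Psi_{x_\alpha,r}$, take a smooth function $\chi_\alpha$ equal to $1$ on the $d_r$-ball of radius $\lambda$ about $x_\alpha$, supported in the ball of radius $C\lambda$, and with bounded first and second $W$-derivatives. Fix $\lambda$ so that $(C+1)\lambda$ is smaller than the lower bound for $d_r(x,y)$ found above.

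Call two centres \emph{neighbours} if their $d_r$-distance is at most $c_1$. Each centre has boundedly many neighbours. So, for a fixed large $N$, we can choose successively unit vectors $\mathbf e_\alpha\in\R^N$ with neighbours receiving orthogonal vectors. We can moreover require each $\mathbf e_\alpha$ to be orthogonal to $\ell$ prescribed vectors. Set
\[
G_r=r\sum_\alpha\chi_\alpha\mathbf e_\alpha,
\]
with $G_r=0$ if $E_r$ is empty.

For the pair above, take $\alpha$ with $d_r(x,x_\alpha)\le\lambda$. Then $\chi_\alpha(x)=1$ and $\chi_\alpha(y)=0$, and every other bump that is nonzero at $x$ or $y$ belongs to a neighbour of $x_\alpha$. Hence
\begin{equation}\label{sep}
|G_r(x)-G_r(y)|\ge r.
\end{equation}
The supports have bounded overlap. So, everywhere on $\B$ and for every tangent vector $\dot z$,
\begin{equation}\label{G}
\begin{gathered}
|G_r|\lesssim r,\qquad|Z_iG_r|\lesssim r^{1-w_i}\quad(w_i\ge2),\\
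|Z_iG_r|\lesssim\mu(\cdot,r),\qquad|d(Z_iG_r)(\dot z)|\lesssim\mu(\cdot,r)\,|\dot z|_r\quad(w_i=1).
\end{gathered}
\end{equation}

\emph{The sum over scales.} Let $j_0$ be a large integer, to be fixed later. We treat each residue class of $j$ modulo $j_0$ separately. Let $r_0>r_1>\cdots$ be the scales $2^{-j}\le1$ of one class, and put
\[
F_k=\sum_{l\le k}G_{r_l},\qquad F=\lim_kF_k.
\]
If $p>2$, we place the $G_{r_l}$ in disjoint blocks of coordinates of $\ell^p$. If $p=2$, they all take values in the same $\R^N$ and are constructed in order. In that case, at scale $r_k$, we require
\[
\mathbf e_\alpha\perp Z_iF_{k-1}(x_\alpha)\qquad\text{for all $i$ of weight one.}
\]
We claim that in both cases, with constants independent of $j_0$,
\begin{equation}\label{pyth}
|Z_iF_k(z)|^p\lesssim\sum_{l\le k}\mu(z,r_l)^p\qquad(w_i=1,\ z\in\B).
\end{equation}
For $p>2$ this is immediate from \eqref{G}. Let $p=2$ and $l<k$. From $\omega(r_l)\le(r_l/r_k)\,\omega(r_k)$ we get
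\[
\mu(\cdot,r_l)\le(r_l/r_k)^\beta\mu(\cdot,r_k),\qquad|\cdot|_{r_l}\le(r_k/r_l)^{1-\beta}|\cdot|_{r_k}.
\]
Let $z$ lie in the support of a bump $\chi_\alpha$ of scale $r_k$. Integrate the last estimate of \eqref{G} along the ray of $\Psi_{x_\alpha,r_k}$ that ends at $z$. This gives
\[
|Z_iG_{r_l}(z)-Z_iG_{r_l}(x_\alpha)|\lesssim(r_k/r_l)^{1-2\beta}\mu(z,r_k).
\]
Summing over $l<k$ and using the orthogonality at $x_\alpha$, we obtain $|\langle Z_iF_{k-1}(z),\mathbf e_\alpha\rangle|\lesssim\mu(z,r_k)$. Therefore
\[
|Z_iF_k(z)|^2\le|Z_iF_{k-1}(z)|^2+C\mu(z,r_k)^2,
\]
and \eqref{pyth} follows.

Suppose that $z\in\B_{3/4}$ and $\theta^*(z)\lesssim r_k$. Then $\sigma\lesssim r_k$, so $\sum_{l\le k}\omega(r_l)^{\beta p}\lesssim1$. Also $(k+1)\delta(z)^p\lesssim1$ by Lemma~\ref{small}. By \eqref{pyth}, $|Z_iF_k(z)|\lesssim1$ for $w_i=1$.

Now let $x,y\in\B_{1/2}$ with $\varrho(x,y)+\theta^*(x)$ small and $\lesssim r_k$. Integrating along the arc described after \eqref{bb}, and using \eqref{G} for the higher weights, we get
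\begin{equation}\label{inc}
|F_k(x)-F_k(y)|\lesssim\sum_i|\tau_i|\,r_k^{1-w_i}.
\end{equation}
Apply this to the last scale $r_k$ that is at least $\varrho(x,y)+\theta^*(x)$, if there is one, and bound the smaller scales by $|G_r|\lesssim r$. Since $F$ is bounded, we obtain for all $x,y\in\B_{1/2}$
\begin{equation}\label{coarse}
|F(x)-F(y)|\lesssim\varrho(x,y)+\theta^*(x).
\end{equation}

Consider next a pair satisfying \eqref{star} and \eqref{vert}, whose scale $r$ is $r_k$. By \eqref{inc}, the larger scales contribute $O((\eta_0+2^{-j_0})r)$ to $F(x)-F(y)$. The smaller scales contribute $O(2^{-j_0}r)$. Fix $j_0$ large and $\eta_0$ small. Then \eqref{sep} gives
\[
|F(x)-F(y)|\gtrsim\varrho(x,y).
\]

It remains to make $F$ Lipschitz. Choose a maximal set $S\subset\B_{1/2}$ whose distinct points satisfy $\varrho(z,z')\ge\min(\theta^*(z),\theta^*(z'))$. By \eqref{coarse}, $F|_S$ is Lipschitz. Let $\tilde F$ be a Lipschitz extension. Every $x\in\B_{1/2}$ is within $\theta^*(x)$ of a point of $S$, so $|\tilde F-F|\lesssim\theta^*$. For $A$ large, the lower bound above therefore holds for $\tilde F$.

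The $j_0$ maps $\tilde F$ and the identity of $\B$, multiplied by a constant, together separate all pairs \eqref{star}. This proves Proposition~\ref{key} and Theorem~\ref{main}.\hfill$\blacksquare$

\subsection{Dimensions two and three}\label{seclow}

We prove Corollary~\ref{low}, taking $p=2$. Condition (c) entered Section~\ref{secsuf} only through Lemma~\ref{small}, and all the patches used there have dimension $\ell\le n$. A nonzero function $c_{ij}^k$ in the definition of $\delta$ has three distinct indices and $w_k\ge2$. So $\delta\equiv0$ if $\ell\le2$, or if all weights are one. This settles the case $n\le2$.

Let $n=3$. If some limit kernel $\h$ is a graded ideal with Heisenberg quotient, then for suitable $v,b\in\g_1$ the triple $(\h,v,b)$ has positive shear and is an $\eta$-triple for every $\eta$. By Theorem~\ref{main}, $M$ does not embed.

Suppose that there is no such limit kernel. Consider a family as in Step 4 with $\ell=3$ and some weight at least $2$. We claim that $\theta^*\gtrsim1$ on $\B_{3/4}$, which makes Lemma~\ref{small} trivial.

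Otherwise we can run the computation in the proof of that lemma along a sequence with $r\to0$. Because the $\bar\xi^k$ are bounded, the $b_i$ form a uniformly nondegenerate basis of $\mathfrak v$. They normalize $\h$ up to $O(r)$. So do the unit vectors of $\h$, by \eqref{hom}, since the bracket of two bounded fields that are $O(r)$ at a point is $O(r)$ there. Hence a subsequence of the spaces $\h$ converges to a limit kernel which is a graded ideal. The quotient has dimension three, is generated by its elements of degree one, and has a nonzero element of degree at least two. It is therefore the Heisenberg algebra, a contradiction.\hfill$\blacksquare$

\end{document}
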